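\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoG}{Theorem (Landau--Page, Gallagher)}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{A short proof of Pintz's theorems on the\\ distribution of gaps between consecutive primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $p_n$ be the $n$-th prime and $d_n=p_{n+1}-p_n$. For a positive function $f$ let
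\begin{equation}
J_f=\{\text{limit points of } d_n/f(n) \text{ in } [0,\infty]\}.
\end{equation}
This is a closed set. Erd\H os \cite{Erd} conjectured that $J_{\log}=[0,\infty]$. Westzynthius \cite{Wes} showed that $\infty\in J_{\log}$, and Goldston, Pintz and Y{\i}ld{\i}r{\i}m \cite{GPY} that $0\in J_{\log}$. After the discovery of bounded gaps between primes, Pintz \cite{Pin1} proved that $J_{\log}$ contains an interval $[0,c]$. Banks, Freiberg and Maynard \cite{BFM} proved that it contains an explicit proportion of the positive reals.

In \cite{Pin2} Pintz extended these results to slowly varying functions with
\begin{equation}\label{range}
f(x)\ll \omega_0(x)\,\frac{\log x\,\log_2x\,\log_4x}{(\log_3x)^2}.
\end{equation}
Here $\log_\nu$ is the iterated logarithm, and $\omega_0(x)\to\infty$ is the unspecified factor by which Maynard \cite{May2} improved Rankin's bound for large gaps. Pintz's proof has three ingredients. The first is the uniform Maynard--Tao theorem of \cite{BFM}, which rests on a modified Bombieri--Vinogradov theorem. The second is an Erd\H os--Rankin covering that spares a given tuple and an exceptional prime. The third is an adaptation of the proof in \cite{May2}. Later Baker and Freiberg \cite{BF} reached $\omega_0(x)=o(\log_3x)$ by adapting the quantitative form of Maynard's method due to Ford, Green, Konyagin, Maynard and Tao \cite{FGKMT}. A more elementary covering that passes Rankin's bound is now available in the tilted sieve (see \cite{Fre}).

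We give a proof that needs no covering construction, no smooth numbers, no exceptional prime and no theorem of Bombieri--Vinogradov type. The only deep result we quote is Gallagher's prime number theorem of 1970.

Let $\cF$ be the class of positive non-decreasing functions with
\begin{equation}\label{class}
f(x)\to\infty,\qquad f(2x)\sim f(x),\qquad f(x)=o(\log x\,\log_2x).
\end{equation}
This allows any $\omega_0(x)=o\bigl((\log_3x)^2/\log_4x\bigr)$ in \eqref{range}, which is more than even the factor $\log_3x$ gained in \cite{FGKMT}. Thus the following results contain Theorems 1--4 and Corollary~1 of \cite{Pin2}, together with their stronger forms $1'$--$4'$ and Corollary~$1'$.

\begin{theorem}\label{t1}
For every $f\in\cF$ there is an (ineffective) $c_f>0$ with $[0,c_f]\subset J_f$.
\end{theorem}

\begin{theorem}\label{t2}
Let $f_1,f_2,\dots$ be a finite or infinite sequence in $\cF$ with $f_{i+1}(x)/f_i(x)\to\infty$ for each $i$. Then $J_{f_i}=[0,\infty]$ for all but at most $48$ indices $i$.
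\end{theorem}

\begin{theorem}\label{t3}
If $f\in\cF$ and $0\le\beta_1<\dots<\beta_{50}$, then $\beta_j-\beta_i\in J_f$ for some $i<j$. The lower density of $J_f$ in $[0,\infty)$ is at least $1/49$.
\end{theorem}

\begin{theorem}\label{t4}
For every $m\ge1$,
\[
\limsup_{n\to\infty}\frac{\min(d_{n+1},\dots,d_{n+m})}{\log n\,\log_2n}>0 .
\]
\end{theorem}

\begin{corollary}\label{c1}
If $\eta(x)\to0$ and $F,\eta F\in\cF$, then some $f\in\cF$ satisfies $J_f=[0,\infty]$ and $\eta(x)F(x)\le f(x)\le F(x)$ for large $x$.
\end{corollary}

We have kept the number $50$ of \cite{Pin2}. For smaller $f$, better constants are known \cite{BFM,Pin3,BF,Mer}.

The proof uses one sieve weight with two factors. One factor favours primes at the points of a tuple, and the other suppresses them at the remaining points of an interval. Both are truncated products of the same shape, and one lemma on independent random variables evaluates both. The passage from this model to the primes uses only that the weight is non-negative and has small level, so no remainder terms have to be summed.

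Several of the ideas are borrowed. The first factor is the weight of Maynard \cite{May1} and Tao. The second is essentially the ``short translates'' weight of OpenAI's work on long gaps \cite{OAI1}; we prove what we need about it. Lau \cite{Lau}, following \cite{OAI2}, also combines favouring and suppressing factors, at the scale $\log x$ and under the Elliott--Halberstam conjecture. The second moment argument for blocks comes from \cite{BFM,Pin3}. Using Gallagher's theorem at scales free of exceptional zeros is Maier's device \cite{Mai}. The deductions in Section~\ref{s5} follow \cite{Pin2,BFM}. Our contribution is the common treatment of the two factors and the transfer by positivity.

\section{A Maynard--Tao theorem for consecutive primes}\label{s2}

A finite set of integers is \emph{admissible} if it misses a residue class modulo every prime. All our results will follow from the next statement.

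\begin{theoA}
There are an absolute constant $\delta>0$ and an unbounded set $\cN\subset\mathbb N$ such that for every $m\ge1$ there is a $K$ with the following property. Let $N\in\cN$, $N>N_0(m)$, and
\[
U=\delta\log N\,\log_2N .
\]
Let $\cH\subset[1,U]$ be admissible and a disjoint union of blocks $\cH_1,\dots,\cH_{50m}$ of $K$ elements each. Then for some $n\in(N,2N]$
\begin{itemize}
\item[\rm(i)] every prime in $(n,n+U]$ lies in $n+\cH$, and
\item[\rm(ii)] at least $m+1$ of the sets $n+\cH_j$ contain a prime.
\end{itemize}
\end{theoA}

Apart from the estimates of Chebyshev and Mertens, we use three classical results. The first two can be found in \cite{Mon}.

\smallskip
\emph{The upper bound sieve.} If one residue class modulo each prime $p\le\sqrt U$ is removed from $[1,U]$, then $O(U/\log U)$ integers remain.

\smallskip
\emph{Selberg's majorant.} For $N,Q>0$ there is a continuous $\Phi\ge\mathbf 1_{[N,2N]}$ on $\mathbb R$ with $\Phi(u)=O_{N,Q}(u^{-2})$, $\int\Phi=N+Q$, and $\widehat\Phi(t)=0$ for $|t|\ge1/Q$.

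\smallskip
The third is \cite[Theorem 7]{Gal}, in the form given in \cite[Lemmas 4.1 and 4.3]{MV}.

\begin{theoG}
There are absolute constants $c_1,c_2,c_3>0$ as follows. The $L$-functions of the primitive characters of conductor at most $Q$ have, in total, at most one real zero $\beta\ge1-c_1/\log Q$, and $\beta<1$. If $\exp(\sqrt{\log X})\le Q\le X^{c_2}$ and $X/3\le u<v\le X$ are integers, then
\begin{equation}\label{gal}
\sum_{q\le Q}\ \sideset{}{^*}\sum_{\chi\bmod q}\Bigl|\sum_{u<p\le v}\chi(p)\log p-\mathbf 1_{q=1}(v-u)\Bigr|
\ll Xe^{-c_3\log X/\log Q}+X^\beta .
\end{equation}
The star indicates primitive characters, and $X^\beta$ is omitted if $\beta$ does not exist.
\end{theoG}

We say that a function $w$ on $\mathbb Z$ has \emph{level} $Q$ if it is a linear combination of periodic functions with periods at most $Q$. If $Q\le N$, then $w$ has period $N!$. Let $\langle w\rangle$ be its mean over all residues $n$ modulo $N!$, and $\langle w\rangle_h$ its mean over those with $(n+h,N!)=1$.

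\begin{lemma}\label{l1}
{\rm(a)} If $w\ge0$ has level $Q\le N$, then
\[
\sum_{N<n\le2N}w(n)\le(N+Q)\langle w\rangle .
\]

{\rm(b)} There are an absolute constant $\theta\in(0,1/20]$ and an unbounded set $\cN\subset\mathbb N$ such that, if $N\in\cN$, $1\le h\le N$ and $w\ge0$ has level $N^\theta$, then
\[
\sum_{\substack{N<n\le2N\\ n+h\ \mathrm{prime}}}w(n)\log(n+h)\ge0.999\,N\langle w\rangle_h .
\]
\end{lemma}

\begin{proof}
(a) By Poisson summation, the sum of $\Phi$ over any residue class modulo $q\le Q$ is $(N+Q)/q$. Hence $\sum_n\Phi(n)w(n)=(N+Q)\langle w\rangle$.

(b) There are arbitrarily large $Q$ for which $\beta$ either does not exist or satisfies $1-\beta\ge c_1/(2\log Q)$. Indeed, if a given $Q$ fails, increase it until equality holds. The same $\beta$ is then still in the exceptional range, so it is still the only such zero. For each large $Q$ of this kind put $N=\lfloor Q^{1/\theta}\rfloor$ in $\cN$. With $X=3N$ the right side of \eqref{gal} is $O(Ne^{-c/\theta})$, where $c=\min(c_1/2,c_3)$. We fix $\theta$ so small that \eqref{gal} applies and its left side is at most $0.001N$.

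On the group of units modulo $N!$ we can write $w(u-h)=\sum_\chi\widehat w(\chi)\chi(u)$, with $\chi$ running over the primitive characters of conductor at most $Q$. The coefficient $\widehat w(\chi)$ is the mean of $w(u-h)\overline\chi(u)$ over this group. It equals $\langle w\rangle_h$ for the trivial character. Since $w\ge0$, we have $|\widehat w(\chi)|\le\langle w\rangle_h$ for every $\chi$. The primes in $(N+h,2N+h]$ are units, so we may sum the expansion over them with weight $\log p$ and apply \eqref{gal}.
\end{proof}

\section{The construction of the weight}\label{s3}

Let $N$ and $\cH$ be as in Theorem~A. We choose $\delta$ small in terms of $\theta$, then $K$ large in terms of $m$, and finally let $N\to\infty$ in $\cN$. Implied constants are absolute, and $o(1)$ is uniform in $\cH$. Put
\[
W=\prod_{p\le\log N/\log_2N}p,\qquad z=(\log N)^2,\qquad
\kappa=\prod_{p\le z}\Bigl(1-\frac1p\Bigr),\qquad D=N^{\theta/5}.
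\]
Then $W=N^{o(1)}$, $\kappa\asymp1/\log_2N$ and $\varphi(W)/W\sim2\kappa$. Take \emph{any} $b$ with $(b+h,W)=1$ for all $h\in\cH$, and let
\[
\cS=\{s\in[1,U]\setminus\cH:\ (b+s,W)=1\},\qquad \cT=\cH\cup\cS,\qquad k=|\cT| .
\]
The upper bound sieve gives $|\cS|\ll\delta\log N$, so we may assume $k\le\log N$. If $n>N$ and $n\equiv b\pmod W$, then all primes in $(n,n+U]$ lie in $n+\cT$.

\medskip\noindent\textbf{An independent model.}
For primes $p\in(z,N]$ and $t\in\cT$, let $\xi_{p,t}\in\{0,1\}$ be independent random variables with $\PP(\xi_{p,t}=1)=1/(p-k+1)$. Let $\cE$ be the event that for each $p$ at most one $\xi_{p,t}$ equals~$1$. Then
\begin{equation}\label{coll}
1-\PP(\cE)\le\sum_{p}\sum_{t\ne t'}\PP(\xi_{p,t}=\xi_{p,t'}=1)\ll\frac{k^2}{z\log z}=o(1).
\end{equation}
For an integer $n$ put $\xi_{p,t}(n)=\mathbf 1_{p\mid n+t}$. Since $p>U$, at most one of these equals $1$ for each $p$. For uniform $n$ modulo $p$, the odds of ``only $\xi_{p,t}$ equals $1$'' against ``none equals $1$'' are $1:(p-k)$, and they are the same in the model. The Chinese remainder theorem therefore gives:
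\begin{equation}\label{law}
\parbox{0.82\textwidth}{\emph{If $n$ is uniform among the residues modulo $N!$ with $n\equiv b\pmod W$, then $\xi(n)$ is distributed as $\xi$ conditioned on $\cE$.}}
\end{equation}

For a function $F$ of the array $\xi$, write $F(n)$ for its value at $\xi(n)$. For $\cA\subset\cT$, let $F^\cA$ be the result of setting $\xi_{p,t}=0$ for all $p$ and all $t\in\cA$. Thus $F(n)=F^\cA(n)$ whenever $n>N$ and $n+\cA$ consists of primes. We write $F^t$ for $F^{\{t\}}$.

From now on $r,r',r_t$ denote squarefree numbers with all prime factors in $(z,N]$, the number $1$ included. Put
\[
\nu(r)=\prod_{p\mid r}\frac1{p-k},\qquad
\psi_{r,t}=\prod_{p\mid r}\psi_{p,t},\qquad
\psi_{p,t}=\begin{cases}-1&\text{if }\xi_{p,t}=1,\\ \nu(p)&\text{if }\xi_{p,t}=0.\end{cases}
\]
Then $\psi_{r,t}(n)$ has period $r$, and $\psi_{r,t}^{\,t}=\nu(r)$. The $\psi_{p,t}$ are independent, with mean $0$ and variance $\nu(p)$. So for real coefficients $c(\mathbf r)$, $\mathbf r=(r_t)$,
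\begin{equation}\label{orth}
\E\Bigl(\sum_{\mathbf r}c(\mathbf r)\prod_t\psi_{r_t,t}\Bigr)^2=\sum_{\mathbf r}c(\mathbf r)^2\prod_t\nu(r_t).
\end{equation}

We need only the order of magnitude of $G(y)=\sum_{r\le y}\nu(r)$:
\begin{equation}\label{G}
\kappa\log y\le G(y)\ll\kappa\log(yz)\qquad(1\le y\le N).
\end{equation}
For the upper bound use $G(y)\le\prod_{z<p\le y}(1+\nu(p))$ and Mertens' theorem. For the lower bound note that $\nu(p)\ge p^{-1}+p^{-2}+\cdots$. Hence $G(y)$ is at least the sum of $1/d$ over all $d\le y$ without prime factors up to $z$, and this is at least $\kappa\sum_{d\le y}1/d$. Partial summation turns \eqref{G} into
\begin{equation}\label{sums}
\sum_{r\le R}\frac{\nu(r)}{L+\log r}\asymp\kappa\log\frac{\log R}{L},\qquad
\sum_{r\le R}\frac{\nu(r)}{(L+\log r)^2}\asymp\frac\kappa L,
\end{equation}
valid for $L\ge\log z$ and $e^{2L}\le R\le N$.

\begin{lemma}\label{l2}
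Let $\cB\subset\cT$ and $R\ge2$. Let $a(r)$ be real, with $a(1)\neq0$ and $a(r)=0$ for $r>R$. Put
\[
I=\sum_r a(r)^2\nu(r),\qquad M=\sum_r a(r)\nu(r),\qquad M_*=\sum_r|a(r)|\nu(r),
\]
and suppose that
\begin{equation}\label{cost}
\frac{|\cB|}{I}\sum_r a(r)^2\nu(r)\log r\le\frac14\log D .
\end{equation}
Define
\[
V_\cB=\sum_{\prod_{t\in\cB}r_t\le D}\ \prod_{t\in\cB}a(r_t)\psi_{r_t,t},\qquad
\tau=\exp\Bigl(2-\frac{\log D}{2\log R}\Bigr).
\]
Then for $\cA\subset\cB$ with $|\cA|=j\le2$ (and with $0^0=1$),
\[
\Bigl|\,I^{\,j-|\cB|}\,\E(V_\cB^\cA)^2-M^{2j}\Bigr|\le\tau M_*^{2j}.
\]
\end{lemma}

\begin{proof}
Let $\rho_t$, $t\in\cB\setminus\cA$, be independent and take the value $r$ with probability $a(r)^2\nu(r)/I$. Let $\rho$ be their product. By \eqref{orth}, $I^{\,j-|\cB|}\E(V_\cB^\cA)^2$ is the expectation of
\[
\Bigl(\sum_{r_1\cdots r_j\le D/\rho}\ \prod_{i=1}^j a(r_i)\nu(r_i)\Bigr)^2 .
\]
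This quantity lies in $[0,M_*^{2j}]$, and it equals $M^{2j}$ if $\rho\le D/R^2$. Put $\alpha=1/\log R$. Since $\rho_t\le R$, we have $\rho_t^\alpha\le1+2\alpha\log\rho_t$, so \eqref{cost} gives $\E\rho^\alpha\le D^{\alpha/2}$. By Markov's inequality, $\PP(\rho>D/R^2)\le e^2D^{-\alpha/2}=\tau$.
\end{proof}

\noindent\textbf{The factor that suppresses primes.}
Take $\cB=\cS$, $R=\exp(\sqrt{\log N})$, and
\[
a(1)=1,\qquad a(r)=-\frac1{B\log r}\quad(1<r\le R),\qquad B=\sum_{1<r\le R}\frac{\nu(r)}{\log r}.
\]
By \eqref{sums} with $L=\log z$ we have $B+1/\log z\gg\kappa\log_2N$, so $B\gg1$. Moreover $M=0$, $M_*=2$, $I\ge1$ and $\sum a(r)^2\nu(r)\log r=1/B$. The left side of \eqref{cost} is thus $O(\delta\log N)$, and we fix $\delta$ so that \eqref{cost} holds. Here $\tau=\exp(2-\theta\sqrt{\log N}/10)$, and Lemma~\ref{l2} with $j=0,1$ gives
\begin{equation}\label{S}
\E(V_\cS^s)^2\le(\log N)^{-2}\,\E V_\cS^2\qquad(s\in\cS).
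\end{equation}
So each point of $\cS$ uses only a bounded amount of $\log D$, whereas covering it by a prime of its own would add about $\log_2N$ to the logarithm of the modulus. This is why no covering is needed.

\medskip\noindent\textbf{The factor that favours primes.}
Take $\cB=\cH$ and
\[
R=N^{1/\sqrt K},\qquad L=\frac{\log N}{K(\log K)^{3/2}},\qquad a(r)=\frac1{L+\log r}\quad(r\le R).
\]
From here on $I$, $M$ and $\tau$ refer to this choice. By \eqref{sums}, $M=M_*\asymp\kappa\log K$ and $I\asymp\kappa/L$. The left side of \eqref{cost} is at most $50mKM/I\ll m\log N/\sqrt{\log K}$, so \eqref{cost} holds for large $K$. Lemma~\ref{l2} gives
\begin{equation}\label{H}
\E(V_\cH^\cA)^2=(1+O(\tau))\,(2\kappa\mu\log N)^{|\cA|}\,\E V_\cH^2\qquad(\cA\subset\cH,\ |\cA|\le2),
\end{equation}
where
\[
\mu=\frac{M^2}{2\kappa I\log N}\asymp\frac{\sqrt{\log K}}{K},\qquad \tau=e^{2-\theta\sqrt K/10}.
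\]
By taking $K$ large we make $\tau$ as small and $K\mu$ as large as we please.

\medskip
Finally, put
\[
V=V_\cH V_\cS,\qquad w(n)=\mathbf 1_{n\equiv b\ (\mathrm{mod}\ W)}\,V(n)^2,\qquad Z=\frac NW\,\E V^2>0 .
\]
The weight $w$ has level $WD^4\le N^\theta$. The factors $V_\cH$ and $V_\cS$ involve disjoint sets of the variables $\xi_{p,t}$. Hence \eqref{S} and \eqref{H} also hold with $V$ in place of $V_\cS$ and $V_\cH$.

\section{Proof of Theorem A}\label{s4}

All sums over $n$ in this section run over $(N,2N]$.

\begin{lemma}\label{l3}
For distinct $h,h'\in\cH$ we have
\begin{gather}
\sum_n w(n)\le(1+o(1))Z,\qquad \sum_{s\in\cS}\ \sum_{n+s\ \mathrm{prime}}w(n)=o(Z),\label{e0}\\
\sum_{n+h,\;n+h'\ \mathrm{prime}}w(n)\le40\mu^2Z,\label{e2}\\
\sum_{n+h\ \mathrm{prime}}w(n)\ge0.99\,\mu Z.\label{e1}
\end{gather}
\end{lemma}

\begin{proof}
Let $F\ge0$ be a function of $\xi$ such that $F(n)$ has level $D^4N^{0.9}$. Since $WD^4N^{0.9}\le N^{0.95}$, Lemma~\ref{l1}(a), \eqref{law} and \eqref{coll} give
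\begin{equation}\label{up}
\sum_{n\equiv b\ (\mathrm{mod}\ W)}F(n)\le(1+o(1))\frac NW\,\E(F\mid\cE)\le(1+o(1))\frac NW\,\E F .
\end{equation}
Taking $F=V^2$ and $F=(V^s)^2$, and using \eqref{S} and $|\cS|\le\log N$, we obtain \eqref{e0}.

For \eqref{e2} we insert a Selberg weight. With $Y=N^{0.45}$ put
\[
\Psi=\frac1\Gamma\sum_{rr'\le Y}\psi_{r,h}\psi_{r',h'},\qquad \Gamma=\sum_{rr'\le Y}\nu(r)\nu(r').
\]
Then $\Psi(n)=1$ if $n+h$ and $n+h'$ are prime, and $\E\Psi^2=1/\Gamma$ by \eqref{orth}. Two applications of \eqref{G} give
\[
\Gamma\ge\kappa\sum_{r\le Y}\nu(r)\log\frac Yr=\kappa\int_1^YG(y)\frac{dy}y\ge\frac{(\kappa\log Y)^2}2 .
\]
Apply \eqref{up} to $F=(V^{\{h,h'\}}\Psi)^2$. Its two factors are independent, so by \eqref{H}
\[
\E F\le(1+O(\tau))\,\frac{8}{0.45^2}\,\mu^2\,\E V^2 .
\]
As $8/0.45^2<39.6$, this proves \eqref{e2}.

For \eqref{e1} we must bound $\langle w\rangle_h$ from below. If $n$ is uniform subject to $(n+h,N!)=1$, then $n\equiv b\pmod W$ with probability $1/\varphi(W)$. Given this, $\xi(n)$ has the law in \eqref{law}, further conditioned on $\xi_{p,h}=0$ for all $p$. Hence
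\begin{equation}\label{low}
\varphi(W)\langle w\rangle_h=\E\bigl((V^h)^2\mid\cE'\bigr)\ge\E\bigl((V^h)^2\mathbf 1_\cE\bigr),
\end{equation}
where $\cE'\supset\cE$ is the event defined like $\cE$ with $\cT\setminus\{h\}$ in place of $\cT$.

We claim that the factor $\mathbf 1_\cE$ may be dropped. Expand $V^h$ as in \eqref{orth}. For both factors of $V$ the function $|a(r)|$ is non-increasing, and for $V_\cH$ we have $a\ge0$. Therefore $|c(\mathbf r)|$ does not increase when some $r_t$ is replaced by a multiple. If we set $\xi_{p,t}=\xi_{p,t'}=1$, that is $\psi_{p,t}=\psi_{p,t'}=-1$, then the coefficient at each $\mathbf r$ with $p\nmid r_tr_{t'}$ becomes a signed sum of at most four terms, each at most $|c(\mathbf r)|$ in size. The other terms disappear. So \eqref{orth} gives
\[
\E\bigl((V^h)^2\mid\xi_{p,t}=\xi_{p,t'}=1\bigr)\le16\,\E(V^h)^2\qquad(t\ne t').
\]
Summing over $p,t,t'$ as in \eqref{coll}, we see that the right side of \eqref{low} is $(1-o(1))\E(V^h)^2$, as claimed.

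Now \eqref{H} and $\varphi(W)\sim2\kappa W$ yield $N\langle w\rangle_h\ge(1-O(\tau)-o(1))\mu Z\log N$. Lemma~\ref{l1}(b) then gives \eqref{e1}.
\end{proof}

Let $X_j(n)$ be the number of primes in $n+\cH_j$, and put $\lambda=40K\mu$. We may assume $\lambda\ge100$. For every integer $X\ge0$,
\[
\mathbf 1_{X>0}\ge1-\Bigl(1-\frac X\lambda\Bigr)^2\ge1.99\,\frac X\lambda-\frac{X(X-1)}{\lambda^2}.
\]
By \eqref{e2} and \eqref{e1}, for each $j$,
\[
\sum_{n:\,X_j(n)>0}w(n)\ge\frac{1.99\cdot0.99-1}{40}\,Z>\frac Z{45}.
\]
Together with \eqref{e0} this shows that
\[
\sum_nw(n)\Bigl(\#\{j:X_j(n)>0\}-m-50m\,\#\{s\in\cS:n+s\text{ prime}\}\Bigr)
\]
is at least $(50m/45-m-o(1))Z>0$. For some $n\equiv b\pmod W$ the bracket is therefore positive. For this $n$ the set $n+\cS$ contains no prime, which gives (i), and more than $m$ of the $X_j(n)$ are positive, which gives (ii). \qed

\section{Proofs of Theorems \ref{t1}--\ref{t4} and Corollary \ref{c1}}\label{s5}

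Take $m=1$ in Theorem~A, and put $q=(50K)!$ and $C=Kq$. Let $N\in\cN$ be large, and suppose that
\begin{equation}\label{u}
0\le u_1<\dots<u_{50}\le U-C,\qquad u_{j+1}-u_j\ge C .
\end{equation}
Let $\cH_j$ consist of the $K$ multiples of $q$ in $(u_j,u_j+C]$. Their union is admissible: it misses the class $1$ modulo each $p\le50K$, and it has only $50K$ elements. By (i) and (ii), some two consecutive primes lie in different sets $n+\cH_i$ and $n+\cH_j$. Thus
\begin{equation}\label{gap}
d_\ell=u_j-u_i+O(1)\qquad\text{for some $i<j$ and some $\ell$ with }N<p_\ell<3N .
\end{equation}
Put $N'=\pi(N)$. Then $\ell\asymp N'$, so every $f\in\cF$ satisfies $f(\ell)\sim f(N')$ and $f(N')=o(U)$.

\begin{proof}[Proof of Theorem \ref{t3}]
The numbers $u_j=\beta_jf(N')$ satisfy \eqref{u} for large $N$. Some pair $i<j$ occurs in \eqref{gap} for infinitely many $N\in\cN$, and then $\beta_j-\beta_i\in J_f$.

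Now take a largest set $\beta_1<\dots<\beta_e$ of non-negative numbers with no positive difference in $J_f$. We have just shown that $e\le49$. By maximality the sets $\beta_i+J_f$ cover $(\beta_e,\infty)$. Hence $J_f\cap[0,x]$ has measure at least $(x-\beta_e)/49$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
If the assertion fails, the open set $(0,\infty)\setminus J_f$ has arbitrarily small elements. Choose $\beta_{50}>\beta_{49}>\dots>\beta_1$ from it, in this order, taking each $\beta_i$ so small that $\beta_j-\beta_i\notin J_f$ for all $j>i$. This contradicts Theorem~\ref{t3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Suppose that $49$ of the functions are exceptional, and relabel them $f_2,\dots,f_{50}$, keeping their order. As $J_{f_j}$ is closed, there is a $\gamma_j\in(0,\infty)\setminus J_{f_j}$. Take $u_1=0$ and $u_j=\gamma_jf_j(N')$ for $j\ge2$. Then \eqref{u} holds for large $N$, and $u_i=o(u_j)$ for $i<j$. So \eqref{gap} gives $d_\ell\sim\gamma_jf_j(\ell)$, with the same $j$ for infinitely many $N$. Hence $\gamma_j\in J_{f_j}$, a contradiction.
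\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
The $49$ functions $(\eta F)^{1-i/50}F^{i/50}$, $1\le i\le49$, belong to $\cF$. Apply Theorem~\ref{t2} to them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}]
Use Theorem~A with the given $m$. Put $q=(50mK)!$ and $\Delta=q\lfloor U/(50mKq)\rfloor$. The set $\cH=\{\Delta,2\Delta,\dots,50mK\Delta\}$ is admissible as before, and we split it into blocks arbitrarily. We obtain $m+1$ consecutive primes in $(N,3N)$, all of them in $n+\cH$. The $m$ gaps between them are at least $\Delta\gg_m\log N\,\log_2N$.
\end{proof}

\end{document}
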